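\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Homeo}{Homeo}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\full}[1]{[\![#1]\!]}

\title[A Thompson-like group of the Menger curve]{Finite Presentation and Simplicity in a Thompson-like Group of the Menger Curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a group $T_\mu$ of homeomorphisms of the Menger curve $\mu$ whose commutator subgroup is finitely presented, simple and dense in $\Homeo(\mu)$, and has non-trivial elements of arbitrarily small support. Moreover, we show that $[T_\mu,T_\mu]$ can be made to contain any given finitely generated group with solvable word problem. In particular, we obtain a new proof of the Boone--Higman conjecture.
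\end{abstract}

\maketitle

\section*{Introduction}

Thompson's groups $V$ and $T$ are finitely presented simple groups that are dense in the homeomorphism group of the Cantor set and in the orientation-preserving homeomorphism group of the circle. In \cite{BF15,BF19} Belk and Forrest began to look for groups that play this role for other spaces, and introduced rearrangement groups of fractals. Tarocchi \cite{T21} proved that the Airplane rearrangement group $T_A$ has a simple and finitely generated commutator subgroup, and asked about finite presentation. In \cite{T23} he found dense rearrangement groups for the Wa\.zewski dendrites and asked when such density occurs. Perego and Tarocchi \cite{PT} then showed that $T_A$ and the dendrite groups have type $F_\infty$.

All of these fractals are finitely ramified: a cell touches the rest of the space in finitely many points, which is why cells can be rescaled independently. This leaves out the Menger curve $\mu$, which contains every one-dimensional continuum and has no local cut points. By a theorem of Anderson \cite{And}, the circle and $\mu$ are the only homogeneous, locally connected, one-dimensional continua.

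In this paper we build a group for $\mu$ that has the properties of $T$ and $V$ recalled above.

\medskip
\noindent\textbf{Main Theorem.}
\emph{Let $L$ be a finitely generated group with solvable word problem. There is a group $T_\mu\le\Homeo(\mu)$ whose commutator subgroup
\begin{enumerate}
\item is finitely presented and simple;
\item is dense in $\Homeo(\mu)$ for the uniform topology;
\item has non-trivial elements supported in every non-empty open set;
\item contains a copy of $L$.
\end{enumerate}}
\medskip

To our knowledge, no finitely presented simple dense subgroup of $\Homeo(\mu)$ was known. The hypothesis on $L$ is necessary, since finitely presented simple groups have solvable word problem. Thus \emph{a finitely generated group has solvable word problem if and only if it embeds in a finitely presented simple dense subgroup of $\Homeo(\mu)$}. Without the reference to $\mu$ this is the Boone--Higman conjecture (see \cite{BBMZ}), which was recently proved in \cite{OAI} by means of Steinberg groups and a self-referential construction of algebras. We do not use that result.

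The group $T_\mu$ does not come from a replacement system. We first build a group $G$ with solvable word problem that contains a certain configuration of homeomorphisms for \emph{every} recursive presentation. One of these presentations describes a large subgroup $J$ of $G$ itself. We then add a homeomorphism $f$ to the corresponding configuration, and show that finitely many relations of the enlarged group imply all the relations of $J$, as well as those involving $f$. Since $G$ is completed before the presentation is chosen, no self-reference is needed.

We rely on the combinatorial model of $\mu$ due to Panagiotopoulos and Solecki \cite{PS}, on the embedding theorem of \cite{BORS} and on a criterion of Brown \cite{Bro}. Several ideas are borrowed as well. Adding singular points to a group is the method of finite germ extensions of Belk, Hyde and Matucci \cite{BHM}. The element $f$ is a geometric form of Higman's rope trick \cite{Hig}, and Lemma \ref{lem_rips} is a variant of the Rips construction \cite{Rips}. Our infinite products follow Mather \cite{Mat} and Galvin \cite{Gal}. The mapping torus in Theorem \ref{thm_criterion} removes a kernel in the same way as the one in \cite{OAI}.

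\medskip
The paper is structured in the following way. Section \ref{sec_prespace} describes the model of $\mu$. In Section \ref{sec_saturated} we introduce saturated groups, and in Section \ref{sec_commutator} we study their commutator subgroups. Section \ref{sec_effective} explains how to build saturated groups with solvable word problem. In Section \ref{sec_base} we construct $G$. Finally, in Section \ref{sec_Tmu} we define $T_\mu$ and prove the Main Theorem.

Throughout, maps are composed from right to left and $[g,h]=ghg^{-1}h^{-1}$. If $G$ is a group of homeomorphisms, $G_U$ is the subgroup of elements that are \textbf{supported in} $U$, meaning that they fix its complement pointwise.

\section{The Menger prespace}\label{sec_prespace}

In this section we describe $\mu$ as a Cantor set in which certain pairs of points are glued.

\subsection{Menger graphs}

A \textbf{graph} is a compact, metrizable, totally disconnected space $W$ with a closed, reflexive, symmetric relation $\sim$ and a closed subset $\partial W$. An \textbf{edge} is a pair of distinct related points. If $U$ and $V$ are disjoint clopen sets, the \textbf{seam} of $U$ toward $V$ is the set of points of $U$ joined by an edge to $V$, and $U$ and $V$ are \textbf{adjacent} if it is non-empty. A \textbf{cell} is a non-empty clopen set that has no partition into two non-empty, non-adjacent clopen sets. We write $\partial U$ for the union of $U\cap\partial W$ and the seam of $U$ toward $W\setminus U$. We write $V\Subset U$ if $V\subseteq U\setminus\partial U$.

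\begin{definition}
A \textbf{Menger graph} is a graph $W$ such that:
\begin{enumerate}[label=(M\arabic*)]
\item $W$ is a cell, and every clopen set is a finite disjoint union of cells;
\item every point lies on at most one edge, and the points of $\partial W$ lie on none;
\item no seam has an isolated point;
\item for every cell $U$ and every partition $\partial U=A_0\sqcup A_1$ into closed, possibly empty sets, there is a partition $U=U_0\sqcup U_1$ into cells with $A_i\subseteq U_i$.
\end{enumerate}
\end{definition}

A cell $U$ of a Menger graph is itself a Menger graph, with boundary $\partial U$. We call an application of (M4) a \textbf{splitting}. By (M3), any seam of $U$ can be assigned to $U_0$, assigned to $U_1$ or shared between the two.

Let $W$ and $W'$ be Menger graphs and let $\beta\colon\partial W\to\partial W'$ be a homeomorphism. A \textbf{matching} is a bijection $U_i\mapsto U_i'$ between partitions of $W$ and $W'$ into cells that preserves adjacency and non-adjacency and satisfies $\beta(U_i\cap\partial W)=U_i'\cap\partial W'$.

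\begin{lemma}\label{lem_extension}
Every matching is induced by an isomorphism $W\to W'$ that extends $\beta$. In particular, $\beta$ extends to an isomorphism.
\end{lemma}

\begin{proof}
Suppose that $U_i$ is split as $V_0\sqcup V_1$. By (M2), $\partial U_i'$ is the disjoint union of $U_i'\cap\partial W'$ and the seams toward the other $U_j'$. Divide the first set as dictated by $\beta$. Assign the seam toward $U_j'$ to side $0$, to side $1$ or to both, according to which of $V_0,V_1$ are adjacent to $U_j$. Then (M4) gives a finer matching. Contracting the edges of spanning trees shows that every refinement of a partition into cells is a succession of splittings. So we can refine alternately in $W$ and in $W'$ until the partitions separate points, and the limit is the required isomorphism.
\end{proof}

\subsection{A functorial model}

\begin{proposition}\label{prop_functor}
For every compact, metrizable, totally disconnected space $Z$ there is a Menger graph $\mathcal M(Z)$ with boundary $Z$ such that the action of $\Homeo(Z)$ extends to an action on $\mathcal M(Z)$ by automorphisms. The fixed set of each non-trivial element has empty interior.
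\end{proposition}

\begin{proof}
We define a countable set $I$ of \emph{cuts} inductively. A cut $k$ consists of:
\begin{itemize}
\item a finite set $F_k$ of earlier cuts that is \emph{closed}, meaning that $F_i\subseteq F_k$ for all $i\in F_k$;
\item for each $i\in F_k$, a function $\varphi_{k,i}\colon\{0,1\}^{F_k\setminus\{i\}}\to\{0,1,*\}$;
\item a continuous function $\zeta_k\colon Z\to\{0,1\}$.
\end{itemize}
Let $\mathcal M(Z)=\{0,1\}^I$, and embed $Z$ by $z\mapsto(\zeta_k(z))_k$. Join $x$ and $y$ by an \emph{edge of type $i$} if they differ exactly at $i$ and
\[ \varphi_{k,i}\big(x|_{F_k\setminus\{i\}}\big)\in\{*,x(k)\}\quad\text{for every $k$ with $i\in F_k$.} \tag{$\star$} \]
A limit of edges is an edge or a single point, so $\sim$ is closed.

Let $F$ be a finite closed set of cuts. The conditions ($\star$) with $k\notin F$ can be satisfied one coordinate at a time. Hence two $F$-cylinders are adjacent if and only if they differ at a single $i$ and ($\star$) holds for all $k\in F$. In particular, if $F\sqcup\{k\}$ is closed, then $k$ divides each $F$-cylinder into two adjacent halves. Adding cuts one at a time, we see that $F$-cylinders are cells, which gives (M1).

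A cut with $\varphi_{k,i}\equiv0$ and $\varphi_{k,j}\equiv1$ shows that no point lies on edges of two types $i\ne j$. A cut with $\varphi_{k,i}\equiv0$ and $\zeta_k\equiv1$ shows that no edge of type $i$ meets $Z$. This gives (M2). Given an edge of type $i\in F$, a cut with $F_k=F$ and $\varphi_{k,i}\equiv*$ takes both values on the edges that agree with it on $F$. This gives (M3).

For (M4), choose a closed $F$ and $\epsilon\colon\{0,1\}^F\to\{0,1\}$ such that $U$ is a union of $F$-cylinders and $A_j=\{x\in\partial U:\epsilon(x|_F)=j\}$. Define a cut $k$ with $F_k=F$ and $\zeta_k(z)=\epsilon(z|_F)$ as follows. If exactly one of the two $F$-cylinders that extend $a\in\{0,1\}^{F\setminus\{i\}}$ lies in $U$, let $\varphi_{k,i}(a)$ be the value of $\epsilon$ on it; otherwise let $\varphi_{k,i}(a)=*$. Then $U_j=\{x\in U:x(k)=j\}$ contains $A_j$. It is a cell, because adjacent $F$-cylinders of $U$ have adjacent halves in $U_j$.

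Finally, $\Homeo(Z)$ permutes $I$ by transport of structure. A non-trivial element moves some function $\zeta$, and hence infinitely many cuts, so it fixes no cylinder pointwise.
\end{proof}

\subsection{Balls and the Menger curve}

From now on $X=\mathcal M(\emptyset)$. We give $\Aut(X)$ the topology of pointwise convergence on clopen sets. A point of $X$ is \textbf{free} if it lies on no edge. Seams are nowhere dense by (M4), so free points are dense. A \textbf{ball in} a cell $W$ is a cell $V\Subset W$ such that $W\setminus V$ is a cell. A \textbf{ball} is a ball in $X$. We will use the following facts freely.

\begin{lemma}\label{lem_balls}
Let $W$ be a cell of $X$.
\begin{enumerate}
\item If two ordered partitions of $W$ into two cells agree on $\partial W$, then an element of $\Aut(X)_W$ maps one to the other. In particular, $\Aut(X)_W$ is transitive on the balls in $W$.
\item A ball in a cell $W'\subseteq W$ is a ball in $W$.
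\item Every free point of $W$ lies in arbitrarily small balls in $W$.
\item If $K\Subset W$ is non-empty and $W\setminus K$ is a cell, then there is a ball $W'$ in $W$ such that $K\Subset W'$ and $W'\setminus K$ is a cell.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) is Lemma \ref{lem_extension} with $\beta=\mathrm{id}$. (2) holds because removing a ball from $W'$ leaves a cell that contains $\partial W'$. For (3), take a small cell $D\Subset W$ about the point and split it into two cells, both adjacent to every maximal cell of $W\setminus D$. Both are balls in $W$. For (4), split $W\setminus K$ with $\partial W$ on one side and the seam toward $K$ on the other.
\end{proof}

\begin{proposition}[cf.\ \cite{PS}]\label{prop_menger}
The quotient $X/{\sim}$ is the Menger curve $\mu$, and $\Aut(X)$ embeds continuously as a dense subgroup of $\Homeo(\mu)$.
\end{proposition}

\begin{proof}
By the proof of Lemma \ref{lem_extension}, every epimorphism with connected fibers from a finite graph onto the adjacency graph of a partition of $X$ into cells is realized by a refinement. This property characterizes the projective Fra\"iss\'e limit of finite connected graphs, and the quotient of that limit is $\mu$ \cite[Section 3]{PS}. The map $\Aut(X)\to\Homeo(\mu)$ is continuous, and it is injective since free points are dense.

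We include a proof of density. Write $|U|$ for the image of $U$ in $\mu$. Let $h\in\Homeo(\mu)$, let $(U_a)$ be a fine partition of $X$ into cells and let $\eta>0$ be small. By Lemma \ref{lem_extension}, it suffices to find a matching $U_a\mapsto V_a$ with $|V_a|$ in the $\eta$-neighborhood of $h|U_a|$.

The sets $O_a=h|U_a\setminus\partial U_a|$ are open and disjoint, and $O_a$ is dense in $h|U_a|$. They are connected, because any two free points of $U_a$ lie in a common ball in $U_a$. Take a partition $(W_j)$ into cells with images of diameter less than $\eta$. Take continua $K_a\subseteq O_a$ such that $K_a$ meets $|W_j\setminus\partial W_j|$ whenever $O_a$ does. Refine $(W_j)$ until no piece meets two of the $K_a$, and give color $a$ to the pieces that meet $K_a$. Each $W_j$ contains a colored piece. Color its remaining pieces one at a time, each like an already colored neighbor in $W_j$.

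The color classes $V_a$ are cells that lie within $\eta$ of $h|U_a|$, so for small $\eta$ no new adjacency appears. If $U_a$ and $U_b$ are adjacent, fix $\xi\in h|U_a|\cap h|U_b|$. By (M2), $\xi$ lies in no third $h|U_c|$. For small $\eta$, the $W_j$ with $\xi\in|W_j|$ form a cell whose colors are exactly $a$ and $b$. So $V_a$ and $V_b$ are adjacent.
\end{proof}

\subsection{Computability}

A graph is \textbf{computable} if its clopen sets are numbered so that the Boolean operations are computable and one can decide emptiness, adjacency, being a cell and meeting the boundary. A point is computable if its membership in clopen sets is decidable. A map is computable if images and preimages of clopen sets can be computed. If $Z$ is computable then so is $\mathcal M(Z)$, and computable homeomorphisms of $Z$ have computable extensions.

An object with decidable properties that is known to exist can be found by search. In particular, Lemma \ref{lem_extension} yields computable isomorphisms from computable data. All statements about computability below are uniform in their data.

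\section{Saturated groups}\label{sec_saturated}

In this section we single out the subgroups of $\Aut(X)$ in which cutting and pasting is possible.

Let $G\le\Aut(X)$. A \textbf{$G$-map} is a graph isomorphism $h\colon K\to K'$ between clopen subsets of $X$ with the following property: $K$ has a finite clopen cover such that each edge of $K$ lies in one member, and $h$ agrees on each member with an element of $G$. The $G$-maps $X\to X$ form a group $\full G$. Note that $h(\partial K)=\partial K'$. So, if $X\setminus K$ and $X\setminus K'$ are cells, then $h$ extends to an automorphism by Lemma \ref{lem_extension}.

\begin{definition}
A group $G\le\Aut(X)$ is \textbf{saturated} if $G=\full G$ and, for every $G$-map $h\colon K\to K'$ such that $X\setminus K$ and $X\setminus K'$ are cells, the extensions of $h$ in $G$ are dense among its extensions in $\Aut(X)$.
\end{definition}

Let $G$ be saturated and let $W$ be a cell. Using $G$-maps that are the identity outside $W$, we obtain:
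\begin{enumerate}[label=(S\arabic*)]
\item $G_W$ is dense in $\Aut(X)_W$. So Lemma \ref{lem_balls}(1) holds for $G_W$, and $G$ is transitive on the pairs $(V,W)$ where $V$ is a ball in a ball $W$.
\item Every $G$-map between balls in $W$ extends to an element of $G_W$. In particular, if $g\in G$ and the free points $y$ and $gy$ lie in $W$, then some element of $G_W$ agrees with $g$ near $y$.
\end{enumerate}

\subsection{Singular points}

An automorphism is \textbf{regular} (for $G$) at a free point or at an edge if it agrees with an element of $G$ on a neighborhood of it, and \textbf{singular} otherwise. By compactness, $\full G$ consists of the automorphisms that are regular everywhere.

\begin{lemma}\label{lem_singular}
Let $G$ be saturated. Let $\mathcal K$ be a set of automorphisms supported in a cell $U$, each regular except possibly at one free point. Then $G^+=\full{\langle G,\mathcal K\rangle}$ is saturated and $G^+_U=\langle G_U,\mathcal K\rangle$.
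\end{lemma}

\begin{proof}
A $G^+$-map $h$ is locally given by words in $G$ and $\mathcal K$, so it is regular for $G$ except at finitely many free points. Let $y$ be one of these, and write $h$ near $y$ as a word. Each letter from $\mathcal K^{\pm1}$ that is regular along the trajectory of $y$ can be replaced by an element of $G$. This gives a word $w=g_nk_n\cdots g_1k_1g_0$ that agrees with $h$ near $y$ and in which every $k_j$ is applied at its singular point. Then $w$ is singular only at $y$, so $w^{-1}h$ has fewer singular points than $h$. By induction, $h$ is an element of $G^+$ composed with a $G$-map. Hence $G^+$ is saturated.

If $h\in G^+_U$, then the trajectory of $y$ under $w$ stays in $U$, so by (S2) we may take all $g_j$ in $G_U$. The induction ends with an element of $\full G_U=G_U$.
\end{proof}

\subsection{Fragmentation}

\begin{lemma}\label{lem_fragmentation}
Let $G$ be saturated. Let $W=T_1\sqcup M\sqcup T_2$ be a partition of a cell into cells, with $T_1$ and $T_2$ not adjacent. Then $G_W$ is generated by $G_{T_1\cup M}$ and $G_{M\cup T_2}$.
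\end{lemma}

\begin{proof}
Let $H$ be the group that they generate and let $g\in G_W$. Take a partition of $W$ into cells that refines both $\{T_1,M,T_2\}$ and its image under $g$. Divide the edges between any two adjacent pieces into three non-empty clopen sets, labelled $1,0,2$. Label the points of $\partial W$ in $T_1,M,T_2$ by $1,0,2$ respectively. Splitting twice, divide each piece into three cells according to these labels, so that part $1$ is not adjacent to part $2$. Let $W^a$ be the union of the parts labelled $a$, and put
\[ A=gT_1\cap W^1,\qquad B=T_2\cap W^2,\qquad A'=g^{-1}A\subseteq T_1. \]
These are cells, and $B$ is disjoint from and not adjacent to $A$ and $A'$.

The middle layer $W^0$ shows that $(M\cup T_2)\setminus B$, $g(T_1\cup M)\setminus A$ and $W\setminus(A\cup B)$ are cells. Hence so are $(T_1\cup M)\setminus A'$ and $W\setminus(A'\cup B)$. By (S1), an element of $G_{M\cup T_2}$ maps $T_2$ to $B$. Since $g$ fixes $\partial W$ pointwise, an element of $G_{T_1\cup M}$ likewise maps $T_1$ to $A'$. Thus $H$ contains $G_{W\setminus B}$ and $G_{W\setminus A'}$.

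The map that equals $g$ on $A'\cup(X\setminus W)$ and the identity on $B\cup(X\setminus W)$ is a $G$-map. By saturation it extends to some $h\in G_{W\setminus B}$. Then $h^{-1}g\in G_{W\setminus A'}$, so $g\in H$.
\end{proof}

We say that $G$ is \textbf{finitely generated on balls} if, for some ball $V$ in some ball $W$, the group $G_V$ lies in a finitely generated subgroup of $G_W$.

\begin{corollary}\label{cor_sandwich}
Let $G$ be saturated and finitely generated on balls. For all cells $V\Subset W$ with $V\ne X$, the group $G_V$ lies in a finitely generated subgroup of $G_W$.
\end{corollary}

\begin{proof}
If $V$ is a ball in $W$, this follows from Lemma \ref{lem_balls}(4) and (S1). In general, split $V$ as $T_1\sqcup M\sqcup T_2$, where $T_1$ and $T_2$ are not adjacent and both are adjacent to every maximal cell of $W\setminus V$. Then $T_1\cup M$ and $M\cup T_2$ are balls in $W$, and Lemma \ref{lem_fragmentation} applies.
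\end{proof}

\section{The commutator subgroup of a saturated group}\label{sec_commutator}

In this section $G$ is saturated and $S=[G,G]$. We prove that $S$ is simple and give a criterion for it to be finitely presented.

\begin{remark}\label{rem_compensate}
Let $g\in G$ and let $y$ be free. By (S2), some $h\in G$ supported in a ball agrees with $g$ near $y$, and $h^{-1}g$ is also supported in a ball. So $G$ is generated by the groups $G_V$ for balls $V$. Conjugating the two factors, we see that \emph{every coset of $S$ has a representative supported in any given ball}.
\end{remark}

\subsection{The simplicity of the commutator subgroup}

\begin{proposition}\label{prop_simple}
The group $S$ is simple and dense in $\Aut(X)$, and $S_V\ne1$ for every ball $V$.
\end{proposition}

\begin{proof}
Applying Remark \ref{rem_compensate} with very small balls shows that $S_W$ is dense in $G_W$ for every cell $W$. With (S1), this gives the last two claims and shows that $S$ is transitive on balls.

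Let $M$ be the normal subgroup of $G$ generated by the groups $[G_V,G_V]$ for balls $V$. Modulo $M$, an element supported in a ball equals conjugates of itself with arbitrarily small support. So any two such elements commute modulo $M$, and $M=S$. Now let $V$ be a ball in $W$ and let $g,h\in G_V$. Multiplying $g$ and $h$ by elements supported in two disjoint balls in $W\setminus V$ does not change $[g,h]$, so $[G_V,G_V]\le[S_W,S_W]$ by Remark \ref{rem_compensate}. Thus $S$ is generated by the groups $[S_W,S_W]$ for balls $W$.

We conclude with the double commutator trick of \cite{Eps}. Let $1\ne n\in N\trianglelefteq S$ and take a ball $W$ with $nW\cap W=\emptyset$. For $g,h\in S_W$ we have $[g,h]=[[g,n],h]\in N$. By transitivity on balls, $N=S$.
\end{proof}

\subsection{A criterion for finite presentation}

A \textbf{chain} at a free point $x$ is a sequence of balls $D_0\supset D_1\supset\cdots$ with intersection $\{x\}$ such that $D_{n+1}$ is a ball in $D_n$. A \textbf{contraction} at $x$ is an automorphism $c$ supported in $D_0$ with $cD_n=D_{n+1}$ for $n\ge1$. The \textbf{germ group} of $G$ at $x$ is the stabilizer of $x$ modulo the elements that are trivial near $x$.

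\begin{theorem}\label{thm_criterion}
The group $S$ is finitely presented if the following conditions hold:
\begin{enumerate}[label=(\alph*)]
\item the germ group of $G$ at some free point $x$ is generated by a contraction $c\in G$;
\item for some ball $V$ in some ball $W$, the inclusion $G_V\to G_W$ factors through a finitely presented group.
\end{enumerate}
\end{theorem}

\begin{proof}
We first explain how to pass from $G$ to $S$. Let $P$ be finitely generated, let $\psi\colon P\to G_W$ be a homomorphism and let $W'\supsetneq W$ be clopen. The image of $P$ in $G/S$ has a free abelian subgroup of finite index; let $P'\le P$ be its preimage. Represent a basis by elements supported in disjoint balls in $W'\setminus W$. This gives a homomorphism $d\colon P'\to G_{W'\setminus W}$ that is congruent to $\psi$ modulo $S$. Then
\[ p\mapsto\psi(p)d(p)^{-1}\ \text{ is a homomorphism $P'\to S_{W'}$ that agrees with $\psi$ on $\psi^{-1}(S)$.} \tag{$\dagger$} \]
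Multiplying $c$ by an element supported in $D_0\setminus D_1$, we may also assume that $c\in S$.

\smallskip
\textit{The stabilizer of $x$ in $S$ is finitely presented.}
Put $S_n=S_{X\setminus D_n}$, so that $cS_nc^{-1}=S_{n+1}$ for $n\geq1$. By (a), the stabilizer is $(\bigcup_nS_n)\rtimes\langle c\rangle$. By (b), ($\dagger$) and (S1), the inclusion $S_1\to S_2$ factors as $\psi\iota$, with $\iota\colon S_1\to P$ and $\psi\colon P\to S_2$ for a finitely presented group $P$. Define $\theta(p)=\iota(c^{-1}\psi(p)c)$. The finitely presented group
\[ \langle P,s\mid s^{-1}ps=\theta(p)\text{ for the generators $p$ of $P$}\rangle \]
maps onto the stabilizer by $\psi$ and $s\mapsto c$. Each of its elements has the form $s^ips^{-j}$. If such an element maps to $1$, then $i=j$ and $\psi(p)=1$. Hence $\theta(p)=1$, and the element is trivial.

\smallskip
\textit{The stabilizer of two points is finitely generated.}
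Take $g\in S$ with $gD_0\cap D_0=\emptyset$ and consider the cells $W_n=X\setminus(D_n\cup gD_n)$ for $n\ge1$. The subgroup of $S$ that fixes $x$ and $gx$ is generated by $c$, $gcg^{-1}$ and $S_{W_1}$. By (b), $G$ is finitely generated on balls. So Corollary \ref{cor_sandwich} and ($\dagger$) place $S_{W_1}$ in a finitely generated subgroup of $S_{W_3}$.

\smallskip
By (S2) and Remark \ref{rem_compensate}, $S$ is $3$-transitive on the orbit $Gx$. Thus it acts on the $2$-skeleton of the simplex spanned by $Gx$, which is simply connected, with finitely many orbits of cells. Vertex stabilizers are finitely presented and edge stabilizers are finitely generated. A group with such an action is finitely presented \cite{Bro}.
\end{proof}

\section{Effective saturated groups}\label{sec_effective}

A group $G\le\Aut(X)$ is \textbf{effective} if it is generated by a uniformly computable sequence of automorphisms and one can decide whether a word is the identity on a given clopen set. In that case one can decide whether a finite list of clopen sets and words describes a $G$-map, since the conditions on edges only involve adjacency of clopen sets. Hence $\full G$ is effective too.

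A computable automorphism $k$ is \textbf{effectively regular off} a computable free point $y$ if, for each clopen $K\not\ni y$, one can compute an element of $G$ that agrees with $k$ on $K$. The basic example is an infinite product of elements of $G$ with disjoint supports that converge computably to $y$.

\subsection{Engines}

A \textbf{ladder} in a ball $Y$, with \textbf{center} a free point $o$, is a partition of $Y\setminus\{o\}$ into cells $C_0,B_0,C_1,B_1,\dots$ that converge to $o$, such that $\partial Y\subseteq C_0$ and the adjacent pairs are exactly $C_nC_{n+1}$, $C_nB_n$ and $B_nC_{n+1}$. The $B_n$ are called \textbf{slots}.

To build a ladder, take a chain at $o$ with $D_0=Y$. Split each $D_{2n+1}\setminus D_{2n+2}$ into two cells that share both of its seams. One of them is $B_n$, and the other together with $D_{2n}\setminus D_{2n+1}$ is $C_n$. By Lemma \ref{lem_extension} we can fix isomorphisms $\phi_n\colon B_0\to B_n$, with $\phi_0=\mathrm{id}$, that carry the seams toward $C_0$ and $C_1$ to the seams toward $C_n$ and $C_{n+1}$. All of this can be done computably.

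\begin{lemma}\label{lem_engine}
Let $H$ be a group with solvable word problem that acts faithfully and computably on $\N$. Then $H$ has a computable action on $X$, supported in $Y$ and fixing $o$, with $h\phi_n=\phi_{h(n)}$ for all $n$. For $h\ne1$, the fixed set of $h$ in $W=Y\setminus\bigcup_nB_n$ has empty interior in $W$.
\end{lemma}

\begin{proof}
Let $Z\subseteq W$ consist of $\partial Y$, the point $o$ and the points joined to a slot. We claim that $W$ is a Menger graph with boundary $Z$. Away from $o$ the axioms are inherited from $X$, and the tails $\{o\}\cup\bigcup_{n\ge j}C_n$ are cells, so only (M4) for a cell $U\ni o$ remains. Take a tail that lies in $U$ together with $C_{j-1}$, and on which the given partition of $\partial U$ is constant. Removing it leaves a cell of $X$. Split this cell, assigning the seam toward the tail to the side to which the tail belongs. This proves the claim.

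By Lemma \ref{lem_extension}, $W$ is isomorphic to $\mathcal M(Z)$ relative to $Z$. The prescribed action on the slots induces a faithful action on $Z$ that fixes $\partial Y$ and $o$. Extend it to $W$ by Proposition \ref{prop_functor}.
\end{proof}

We call such an action an \textbf{engine} for $H$.

\subsection{A generic construction}

\begin{proposition}\label{prop_generic}
Given a computable sequence of engines in disjoint balls, there is an effective saturated group $\Gamma_0$ for which every element of every engine is effectively regular off its center.
\end{proposition}

\begin{proof}
A \emph{chart} is the restriction of a computable automorphism to a clopen set. Call a uniformly computable family $\mathcal T$ of charts \emph{tame} if it is closed under composition, inversion and restriction, and if for each $g\in\mathcal T$ the interior $I(g)$ of its fixed set is clopen and can be computed. We start from the restrictions of finite products of engine elements to clopen sets that miss the centers of the engines involved. Such a set meets finitely many of their slots, so this family is tame by Lemma \ref{lem_engine}.

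\smallskip
\textit{Claim.} Let $\mathcal T$ be tame, $h$ a computable automorphism and $W$ a cell. In any basic neighborhood of $h$ in $h\Aut(X)_W$ one can compute an element $c$ such that $\mathcal T$ and $c|_W$ generate a tame family.

\smallskip
Consider a word $w=g_nc^{\epsilon_n}\cdots g_1c^{\epsilon_1}g_0$ with $n\ge1$, $g_j\in\mathcal T$ and $\epsilon_j=\pm1$, where $c$ stands for $c|_W$. Say that $w$ is \emph{reduced on} a non-empty clopen set $U$ if it is defined on $U$ and, whenever $\epsilon_{j+1}=-\epsilon_j$, the image of $U$ to which $g_j$ is applied misses $I(g_j)$. This is a decidable clopen condition on $c$. We require that
\[ \text{if $w$ is reduced on $U$, then $w$ moves a point of $U$.} \tag{$*$} \]
This is an open and recursively enumerable condition on $c$. We show that it is dense.

Suppose that $w$ is reduced on $U$, and follow a free point $x\in U$. We arrange inductively that the point $x_j$ to which $c^{\epsilon_j}$ is applied is \emph{new}, meaning that its image under $c^{\epsilon_j}$ is not determined by the earlier steps. This is clear for $x_1$. Given a new $x_j$, modify $c^{\epsilon_j}$ on a very small ball about $x_j$. The earlier steps are unaffected and $w$ stays reduced on $U$. By Lemma \ref{lem_balls}, we can place $x_j'=c^{\epsilon_j}x_j$ in any non-empty open subset of the image of that ball. To make $g_jx_j'$ new, or different from $x$ when $j=n$, we must avoid finitely many points. If $\epsilon_{j+1}=-\epsilon_j$ we must also avoid the fixed set of $g_j$, which is nowhere dense there. So ($*$) is dense.

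Lemma \ref{lem_extension} provides a computable dense sequence in $h\Aut(X)_W$. Meeting the conditions ($*$) one after another, as in the proof of Baire's theorem, we obtain a computable $c$ that satisfies all of them. Now take any word and partition its domain by the preimages of the sets $I(g_j)$. On each piece, either a subword $c^{-\epsilon}g_jc^{\epsilon}$ cancels, or the word lies in $\mathcal T$, or it is reduced. In the last case its fixed set there has empty interior. By induction on length we can compute $I(w)$, which proves the claim.

\smallskip
We apply the claim repeatedly, dovetailing two kinds of tasks.
\begin{itemize}
\item The automorphism $h$ is an engine element, and $W$ is a member of the chain at its center.
\item We are given a $G'$-map $K\to K'$, where $G'$ is generated by the elements $c$ chosen so far and both complements are cells, together with a matching between the complements. Then $W=X\setminus K$, and $h$ is a computable extension that induces the matching. We require $c$ to induce it too.
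\end{itemize}
In both cases $c$ is a finite union of charts of the enlarged family. Hence the group $G''$ generated by all the elements $c$ is effective, and $\Gamma_0=\full{G''}$ has the required properties.
\end{proof}

\subsection{Adding a singular point}

Let $G$ be effective and saturated.

\begin{lemma}\label{lem_transport}
Let $(D_n)$ and $(D_n')$ be computable chains at $y$ and $y'$ with $D_0=D_0'$. There is an automorphism $\tau$ supported in $D_0$ with $\tau D_n=D_n'$ for all $n$, such that $\tau$ and $\tau^{-1}$ are effectively regular off $y$ and $y'$. In particular, there is a contraction at $y$ that is effectively regular off $y$.
\end{lemma}

\begin{proof}
Let $\tau_0=1$ and $\tau_{n+1}=u_n\tau_n$, where $u_n\in G_{D_n'}$ maps $\tau_nD_{n+1}$ to $D'_{n+1}$. The limit $\tau$ agrees with $\tau_n$ outside $D_n$.
\end{proof}

A computable free point $y$ is \textbf{generic} if every element of $G$ that fixes $y$ is trivial near $y$. For each $g$, the points that $g$ moves or near which $g$ is trivial form a dense, recursively enumerable open set. The same holds for the complement of a seam or of a computable point. So in any ball we can compute a generic point that avoids the orbits of finitely many given computable points.

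\begin{lemma}\label{lem_adjoin}
Let $y$ be generic. Let $\mathcal K$ be a group generated by a computable sequence of automorphisms that fix $y$ and are effectively regular off $y$. Suppose that one can decide whether an element of $\mathcal K$ is trivial near $y$, and if so compute a neighborhood on which it is trivial. Then $\full{\langle G,\mathcal K\rangle}$ is effective and saturated. Its germ group at $y$ is that of $\mathcal K$, and at points outside $Gy$ it has the same germs as $G$.
\end{lemma}

\begin{proof}
Saturation is Lemma \ref{lem_singular}. Consider a word $w$ in $G$ and $\mathcal K$ near a point $x$. Replace each letter from $\mathcal K$ that is not applied at $y$ by an element of $G$. A product of letters from $G$ between two of the remaining letters fixes $y$, so it is trivial near $y$ and can be deleted. Thus near $x$ the word reduces to an element of $G$, or to $g'kg$ with $gx=y$. This proves the claims on germs.

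If moreover $w$ is trivial near $x$, then $k$ agrees near $y$ with an element of $G$. So $k$ is trivial near $y$ and can be deleted too. Each of these steps can be certified on a small clopen neighborhood of $x$. By compactness, triviality of $w$ on a clopen set is recursively enumerable. Non-triviality is recursively enumerable because $w$ is computable.
\end{proof}

We refer to this operation as \textbf{adjoining $\mathcal K$ at $y$}.

\section{\texorpdfstring{The base group $G$}{The base group G}}\label{sec_base}

Fix a finitely generated group $L$ with solvable word problem. Also fix balls $U_0\subset U_1\subset\dots\subset U_5$, each of which is a ball in the next.

\subsection{Covers of recursive presentations}

\begin{lemma}\label{lem_rips}
There are infinite finitely generated groups $Q_1,Q_2,\dots$ with uniformly solvable word problem and the following property. If $J=\langle s_1,\dots,s_k\rangle$ is recursively presented, then some $Q_m$ has a presentation on generators $s_1,\dots,s_k,z_1,z_2$ that becomes a presentation of $J$ when $z_1$ and $z_2$ are deleted.
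\end{lemma}

\begin{proof}
Let $m$ encode $k$ and a machine that enumerates reduced words in the $s_j$. Let $r_n$ be the word output at step $n$, or the empty word if there is none. Put $N_0=0$ and $N_n=2N_{n-1}+|r_n|+100$. Give $Q_m$ the relators
\[ r_n\,z_1^{N_n}z_2\,z_1^{N_n+1}z_2\cdots z_1^{2N_n}z_2\qquad(n\ge1). \]
No piece contains a block $(z_2z_1^jz_2)^{\pm1}$. So the pieces of the $n$-th relator have length at most $6N_n$, while the relator has length at least $N_n^2$. The presentation is therefore $C'(1/6)$, and the relators of bounded length can be listed. Dehn's algorithm \cite[Chapter V]{LS} solves the word problem and shows that $z_1$ has infinite order.
\end{proof}

Let $Q=L*Q_1*Q_2*\cdots$.

\begin{lemma}\label{lem_Lambda}
The group $Q$ embeds computably in a finitely presented group $\Lambda$ in which the word problem and membership in $Q$ are decidable.
\end{lemma}

\begin{proof}
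List generators $q_0=1,q_1,q_2,\dots$ of $Q$. Take the HNN extension of $Q*F(u,v)$ that conjugates $v^{-j}uv^j$ to $q_ju^{-j}vu^j$ for all $j\ge0$. It is generated by $u$, $v$ and the stable letter. Membership in the associated subgroups is decided by projecting to $F(u,v)$, so Britton's lemma decides the word problem and membership in $Q$.

By \cite[Theorem 1.1]{BORS}, a finitely generated group with solvable word problem embeds without distortion in a finitely presented group with a recursive isoperimetric function. Such a group has solvable word problem, and membership in an undistorted subgroup is then decidable.
\end{proof}

Let $\Omega=\Lambda/Q$. The wreath product $H=\Z\wr_\Omega\Lambda$ has solvable word problem and acts faithfully on $(\Omega\times\Z)\sqcup\Lambda$. Here $\Lambda$ acts by left multiplication on $\Omega$ and on itself. The remaining generator $\sigma$ maps $(Q,n)$ to $(Q,n-1)$ and fixes all other points.

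In disjoint balls $Y,Y_1,Y_2,\dots$ in $U_0$ we place an engine for this action of $H$ and engines for the left regular actions of $Q_1,Q_2,\dots$, with the slot $B_0$ corresponding to $1\in Q_m$. Let $\Gamma_0$ be the group given by Proposition \ref{prop_generic}.

\subsection{Completing the engines}

Fix $m$, and let $\rho$ be the engine for $Q_m$, with center $o$ and slots $B_n$. For a subset $E\subseteq B_0$ we write $E_n=\phi_nE$.

\begin{lemma}\label{lem_device}
One can compute a ball $E$ in $B_0$, an element $v\in(\Gamma_0)_{B_0}$ and automorphisms $a_0,a_1,a_2,t$ that are supported in $Y_m$, fix $o$ and are effectively regular off $o$, such that:
\begin{enumerate}
\item each $a_j$ is trivial on every $E_n$;
\item $t=\phi_n\phi_{n+1}^{-1}$ on $E_{n+1}$ and $t=v$ on $E_0$, and $vE_0$ is disjoint from every $E_n$;
\item $Y_m\setminus\{o\}$ is an increasing union of cells $V_n\supseteq\partial Y_m$ with $V_{n+1}=a_ju_nV_n$, where $j\equiv n\pmod 3$ and $u_n\in(\Gamma_0)_{B_n}$;
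\item the germs at $o$ of $\rho(Q_m),a_0,a_1,a_2,t$ generate the free product of $Q_m$ and the free group $F_4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Split $B_0$ into cells $B^-,M,B^+$ such that $B^-$ contains the seam toward $C_0$, $B^+$ contains the seam toward $C_1$ and $M$ is adjacent to both. Choose balls $E$ in $M$, $N$ in $M\setminus E$ and $E'$ in $B^-$. Let $M^\circ=M\setminus(E\cup N)$. Define the cells
\[ R_n=B^+_{n-1}\cup C_n\cup B_n^-,\qquad V_n=R_0\cup M_0\cup\dots\cup M_{n-1}\cup R_n, \]
where $B^+_{-1}=\emptyset$.

By (S1), some $u_n\in(\Gamma_0)_{B_n}$ maps $B_n^-$ to $B_n^-\cup M_n$, and so maps $V_n$ to $V_n\cup M_n$. Next consider the cell $R_n\cup M_n^\circ\cup R_{n+1}\cup M_{n+1}^\circ\cup R_{n+2}$, whose boundary misses $R_{n+1}$. By (S1), some $\eta_n\in\Gamma_0$ supported in it maps $R_n\cup M_n^\circ$ to $R_n\cup M_n^\circ\cup R_{n+1}$, and so maps $V_n\cup M_n$ to $V_{n+1}$. The products $a_j=\prod_{n\equiv j\ (3)}\eta_n$ have factors with disjoint supports, and they satisfy (1) and (3).

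Take $v\in\Gamma_0$ supported in $B_0\setminus N$ with $vE=E'$. By (S2), some $w_n\in\Gamma_0$ supported in $(M_n\setminus N_n)\cup R_{n+1}$ maps $E'_{n+1}$ to $E_n$ by $\phi_nv^{-1}\phi_{n+1}^{-1}$. Then $t=\big(\prod_nw_n\big)\big(\prod_n\phi_nv\phi_n^{-1}\big)$ satisfies (2).

So far the four elements are trivial on every $N_n$. We multiply each of them, say $x$, by a product $\prod_n\phi_n\nu(x,n)\phi_n^{-1}$ with $\nu(x,n)\in(\Gamma_0)_N$. This preserves (1)--(3). An element of $Q_m*F_4$ with non-trivial image in $Q_m$ moves every $N_n$. Any other non-trivial element $w$ is a reduced word in the free generators $q^{-1}xq$, and it acts on $N_n$ as the same word in the values $\nu(x,q(n))$.

By (S1) and Lemma \ref{lem_extension}, $(\Gamma_0)_N$ induces all permutations of arbitrarily large finite families of balls. As free groups are residually finite, it satisfies no law. List each $w$ infinitely often. At its turn, take $n$ so large that the values involved are still unassigned, and assign them so that $w$ is non-trivial on $N_n$. Then set the first unassigned value equal to $1$. This gives (4).
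\end{proof}

\subsection{\texorpdfstring{The construction of $G$}{The construction of G}}\label{subsec_construction}

For $m=1,2,\dots$ we obtain $\Gamma_m$ from $\Gamma_{m-1}$ by five applications of Lemma \ref{lem_adjoin}. Each new point is generic for the current group and lies outside the orbits of all the points used before. So the orbits and germ groups of those points never change afterwards. Everything that we adjoin is supported in $U_0$.

\smallskip
\textit{Step 1: two copies of the engine for $Q_m$.}
For $i=1$ and then $i=2$, choose a new point $p_i\in Y_m$. By Lemma \ref{lem_transport} for $\Gamma_0$, choose $\tau_i$ supported in $Y_m$ with $\tau_io=p_i$. Adjoin at $p_i$ the group $A_i$, where
\[ A_1=\tau_1\langle\rho(Q_m),a_0,a_1,a_2\rangle\tau_1^{-1},\qquad A_2=\tau_2\langle\rho(Q_m),a_0,a_1,a_2,t\rangle\tau_2^{-1}. \]
The hypothesis on germs holds by Lemma \ref{lem_device}(4). Write $\rho_i(q)=\tau_i\rho(q)\tau_i^{-1}$. Note that the maps $\tau_i$ are not adjoined.

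\smallskip
\textit{Step 2: two actions of $\Lambda$.}
For $i=1$ and then $i=2$, move the engine for $H$ to a new point $y$ in the same way, and denote the moved action by $h\mapsto\bar h$. Choose $\delta\in(\Gamma_0)_{U_0}$ that maps $Y_m$ into the slot $(Q,0)$, and put $\rho_i'(q)=\delta\rho_i(q)\delta^{-1}$. Extend $\rho_i'$ to $Q$ by the retraction $Q\to Q_m$, and let $\rho_i'(q)_{(\omega,n)}$ be its copy in the slot $(\omega,n)$.

Choose computable coset representatives $\lambda_\omega$ with $\lambda_Q=1$, and consider the cocycle $\kappa(\lambda,\omega)=\lambda_{\lambda\omega}^{-1}\lambda\lambda_\omega\in Q$. Then
\[ \alpha_i(\lambda)=\bar\lambda\prod_{\omega\in\Omega,\ n\ge1}\rho_i'\big(\kappa(\lambda,\omega)\big)_{(\omega,n)} \]
defines a faithful action of $\Lambda$. Put $\sigma_i=\bar\sigma$. Since $\sigma$ commutes with $Q$ and $\kappa(q,Q)=q$, for all $q,q'\in Q_m$ we have
\begin{equation}\label{eq_first}
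\sigma_i\alpha_i(q)\sigma_i^{-1}=\alpha_i(q)\rho_i'(q),\qquad[\alpha_i(q),\rho_i'(q')]=1.
\end{equation}

We adjoin $\langle\alpha_i(\Lambda),\sigma_i\rangle$ at $y$. Let us check the hypothesis on germs. A word with non-trivial image in $H$ has a non-trivial germ at $y$, by Lemma \ref{lem_engine}. A word with trivial image acts only inside the slots. By the cocycle identity, it is trivial on every slot whose trajectory never passes between $(Q,0)$ and $(Q,1)$, and the finitely many other slots can be computed.

\smallskip
\textit{Step 3: commutators.}
At a new point $y$ take a chain $(D_n)$, a contraction $c$ as in Lemma \ref{lem_transport} and a ball $B$ in $D_1\setminus D_2$. Adjoin the group generated by $c$ and the elements $g^\infty=\prod_{n\ge0}c^ngc^{-n}$ for $g\in(\Gamma_{m-1})_B$. Note that $g=[g^\infty,c]$. Each $c^jg^\infty c^{-j}$ agrees with $g^\infty$ on a computable neighborhood of $y$, and the germ group is $\Z\times(\Gamma_{m-1})_B$. So the hypothesis on germs holds.

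\smallskip
The union $\Gamma=\bigcup_m\Gamma_m$ is effective and saturated. By Step 3 and (S1):
\begin{equation}\label{eq_perfect}
\Gamma_V\le[\Gamma_W,\Gamma_W]\quad\text{whenever $V$ is a ball in a ball $W$.}
\end{equation}

We apply Lemma \ref{lem_adjoin} twice more. First, at a new point take $(D_n)$, $c$ and $B$ as in Step 3. Let $(b_n)$ be a computable sequence in $\Gamma_B$ in which every finite sequence of elements of $\Gamma_B$ occurs infinitely often as a block. Adjoin $\langle b,c\rangle$, where $b=\prod_{n\ge0}c^nb_nc^{-n}$. The germs of $b$ and $c$ freely generate a free group, because $\Gamma_B$ satisfies no law. Second, adjoin a contraction $c_*$ at a new point $x_*$. We call the resulting group $G$.

\subsection{\texorpdfstring{Finite generation in $G$}{Finite generation in G}}

\begin{proposition}\label{prop_G}
The group $G$ is effective, saturated and finitely generated on balls, and $[G,G]$ contains a copy of $L$.
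\end{proposition}

\begin{proof}
The first two claims hold by Lemma \ref{lem_adjoin}, and $\alpha_1(L)\le[G,G]$ by \eqref{eq_perfect}.

Take $1\ne g_0\in\Gamma_B$. The element $c^{-n}bc^n$ acts on $B$ as $b_n$, so $\langle b,c,g_0\rangle$ contains the normal closure of $g_0$ in $\Gamma_B$. By the double commutator trick it contains $[\Gamma_W,\Gamma_W]$ for some ball $W$ in $B$. By \eqref{eq_perfect} it then contains $\Gamma_V$ for a ball $V$ in $W$. Conjugating $(V,D_0)$ to $(U_0,U_1)$ by an element of $\Gamma$, we see that $\Gamma_{U_0}$ lies in a finitely generated subgroup of $G_{U_1}$. Finally, $G_{U_0}=\langle\Gamma_{U_0},b,c,c_*\rangle$ by Lemma \ref{lem_singular}.
\end{proof}

For each $m$, the points $p_1,p_2,x_*$ lie in distinct $G$-orbits, and the germ group of $G$ at $p_i$ is that of $A_i$. Let $H_i^j$ be the stabilizer of $p_i$ in $G_{U_j}$.

\begin{lemma}\label{lem_stabilizers}
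For $i,j\in\{1,2\}$, the group $H_i^j$ lies in a finitely generated subgroup of $H_i^{j+1}$.
\end{lemma}

\begin{proof}
Carry the data of Lemma \ref{lem_device} to $p_i$ by $\tau_i$, keeping the same names. Consider the cells $V_n^*=V_n\cup(U_j\setminus Y_m)$. The group $H_i^j$ is generated by $A_i$ and the groups $G_{V_n^*}$.

Take $n_0$ with $B_0\subseteq V_{n_0}$. Take a ball $D$ about $p_i$ so small that $V^*_{n_0}\Subset U_{j+1}\setminus D$. By Corollary \ref{cor_sandwich}, $G_{V^*_{n_0}}$ lies in a finitely generated subgroup of $G_{U_{j+1}\setminus D}$. Let $F$ be generated by this subgroup and $A_i$. Since $\rho_i(Q_m)$ is transitive on the slots, $F$ contains every $G_{B_n}$. By Lemma \ref{lem_device}(3), some element of $F$ maps $V_n^*$ to $V_{n+1}^*$. So $F$ contains every $G_{V_n^*}$.
\end{proof}

\section{\texorpdfstring{The group $T_\mu$}{The group Tmu}}\label{sec_Tmu}

In this section we enlarge $G$ so that condition (b) of Theorem \ref{thm_criterion} holds.

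\subsection{\texorpdfstring{The elements of $T_\mu$}{The elements of Tmu}}

By Proposition \ref{prop_G} there is a group $J=\langle s_1,\dots,s_k\rangle$ with $G_{U_3}\le J\le G_{U_4}$, and $J$ has solvable word problem. Choose $m$ as in Lemma \ref{lem_rips}, and let $\pi\colon Q_m\to J$ be the map that kills $z_1$ and $z_2$. From now on we use the objects built for this $m$. We carry $E,v,t$ and the $\phi_n$ to $p_2$ by $\tau_2$, keeping their names.

Choose $\gamma\in G_{U_5}$ with $\gamma U_4=E$. We write the points of $\bigcup_nE_n$ as pairs $(q,x)=\rho_2(q)\gamma x$, with $q\in Q_m$ and $x\in U_4$. Define automorphisms $\hat g$ (for $g\in J$) and $f_0$, trivial outside $\bigcup_nE_n$, by
\[ \hat g(q,x)=(q,gx),\qquad f_0(q,x)=(q,\pi(q)x). \]
Let $\hat J=\{\hat g:g\in J\}$ and $f=f_0\tau_2\tau_1^{-1}$. These maps are supported in $U_0$. Each $\hat g$ is regular for $G$ away from $p_2$. The map $f$ is regular away from $p_1$, and $fp_1=p_2$.

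\begin{definition}
$T_\mu=\full{\langle G,\hat J,f\rangle}$.
\end{definition}

Since $\rho_2(q')(q,x)=(q'q,x)$, for $q\in Q_m$ and $g\in J$ we have
\begin{equation}\label{eq_second}
f\rho_1(q)f^{-1}=\rho_2(q)\,\widehat{\pi(q)},\qquad[\rho_2(q),\hat g]=1.
\end{equation}
Put $\beta=v\gamma$. By Lemma \ref{lem_device}(2), for $g,g'\in J$ we have
\begin{equation}\label{eq_third}
t\hat gt^{-1}=\hat g\cdot\beta g\beta^{-1},\qquad[\hat g,\beta g'\beta^{-1}]=1.
\end{equation}

\begin{lemma}\label{lem_germs}
For every $j$, the group $\hat J$ normalizes $H_2^j$, and $fH_1^jf^{-1}\le H_2^j\hat J$. If $\hat g$ is regular at $p_2$, then $g=1$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem_device}, an element of $A_2$ maps all but finitely many of the sets $E_n$ to sets $E_{n'}$, by means of $\phi_{n'}\phi_n^{-1}$. So its germ at $p_2$ commutes with that of $\hat g$, and can equal it only if $g=1$. Hence, for $x\in H_2^j$, the element $\hat gx\hat g^{-1}$ is regular everywhere and lies in $H_2^j$.

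By Lemma \ref{lem_device}(1), $f$ conjugates $\tau_1a_l\tau_1^{-1}$ to $\tau_2a_l\tau_2^{-1}$. Together with \eqref{eq_second}, this gives $fA_1f^{-1}\le\langle A_2,\hat J\rangle$. So for $x\in H_1^j$ there is $g\in J$ such that $fxf^{-1}\hat g^{-1}$ is regular at $p_2$. It is then regular everywhere and lies in $H_2^j$.
\end{proof}

\subsection{A finite set of relations}

By Lemma \ref{lem_stabilizers}, there are finitely generated groups $F_1,F_2$ with $H_1^1\le F_1\le H_1^2$ and $H_2^2\le F_2\le H_2^3$. Fix $g_*\in G_{U_1}$ with $g_*U_0\cap U_0=\emptyset$, and fix a word in the $s_j$ for each element of $J$. Let $P$ be the group with generators $s_j$, $\hat s_j$, $f$, $\beta$ and the following relations.
\begin{enumerate}[label=(R\arabic*)]
\item For $i=1,2$, the defining relators of $\Lambda$, evaluated on the images of its generators under $\alpha_i$.
\item The relations \eqref{eq_first}, \eqref{eq_second} and \eqref{eq_third}, for generators $q,q'$ of $Q_m$ and $g,g'$ of $J$. Here $\alpha_i(q)$ is written as a product of the images of the generators of $\Lambda$, and $\rho_i'(q)$ is written as $\delta\rho_i(q)\delta^{-1}$.
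\item For each generator $x$ of $F_2$, the relations that express $\hat s_j^{\pm1}x\hat s_j^{\mp1}$ as elements of $H_2^3$. For each generator $x$ of $F_1$, the relation that expresses $fxf^{-1}$ as an element of $H_2^2\hat J$.
\item $[k,g_*k'g_*^{-1}]=1$ for all $k,k'$ among $f$ and the $\hat s_j$.
\end{enumerate}
These finitely many relations hold in $T_\mu$, so there is a homomorphism $P\to(T_\mu)_{U_5}$.

\begin{lemma}\label{lem_lift}
In $P$, both the $s_j$ and the $\hat s_j$ satisfy all the relations of $J$.
\end{lemma}

\begin{proof}
Let $r$ be a defining relator of $Q_m$, and let $\bar r$ be the word obtained from it by deleting $z_1$ and $z_2$. We write $r(\alpha_i)$ for its value in $P$ on the elements $\alpha_i(q)$, and similarly for the other tuples. By (R1), $r(\alpha_i)=1$. By \eqref{eq_first},
\[ 1=\sigma_i\,r(\alpha_i)\,\sigma_i^{-1}=r(\alpha_i)\,r(\rho_i'), \]
so $r(\rho_1)=r(\rho_2)=1$. By \eqref{eq_second},
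\[ 1=f\,r(\rho_1)f^{-1}=r(\rho_2)\,\bar r(\hat s), \]
so $\bar r(\hat s)=1$. By \eqref{eq_third},
\[ 1=t\,\bar r(\hat s)\,t^{-1}=\bar r(\hat s)\cdot\beta\,\bar r(s)\beta^{-1}, \]
so $\bar r(s)=1$. The words $\bar r$ present $J$.
\end{proof}

We may therefore regard $J$ and $\hat J$ as subgroups of $P$. It remains to deal with the relations that mix them with each other and with $f$.

\begin{proposition}\label{prop_factor}
The inclusion $(T_\mu)_{U_1}\to(T_\mu)_{U_5}$ factors through $P$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem_singular}, $(T_\mu)_{U_1}$ is generated by $G_{U_1}$ and the \emph{singular letters} $f^{\pm1},\hat s_j^{\pm1}$. We must show that a word $w$ in these generators that is trivial in $T_\mu$ is trivial in $P$.

By (R3), $\hat J$ acts on $H_2^2$ by conjugation in $P$ as it does in $T_\mu$. So $\Pi=H_2^2\hat J$ is a subgroup of $P$. By Lemma \ref{lem_germs} it maps injectively to $T_\mu$. Again by (R3), $fH_1^1f^{-1}\le\Pi$ in $P$.

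Define the \emph{source} $s(k)$ of a singular letter $k$ to be $p_1$ if $k=f$, and $p_2$ otherwise. Its \emph{target} is $ks(k)=s(k^{-1})$. We have:
\begin{equation}\label{eq_conj}
\text{if $x\in G_{U_1}$ is trivial near $s(k)$, then $kxk^{-1}\in G_{U_1}$ holds in $P$.}
\end{equation}
Indeed, in $T_\mu$ this conjugate is some $x'\in G_{U_1}$. For $k\ne f^{-1}$ the equality $kxk^{-1}=x'$ takes place in $\Pi$. For $k=f^{-1}$ the same is true of the equality $x=fx'f^{-1}$.

\smallskip
\textit{Sorting the word.}
The \emph{label} of a singular letter of $w$ is the point that the part of $w$ to its right carries to its source. We claim that two consecutive singular letters with different labels can be interchanged in $P$, together with their labels.

Consider such a subword $k_2gk_1$ with $g\in G_{U_1}$, and let $z$ be the target of $k_1$. Then $gz\ne s(k_2)$, and also $g_*z\ne s(k_2)$. By (S2), some $u\in G_{U_1}$ is trivial near $s(k_2)$ and agrees with $gg_*^{-1}$ near $g_*z$. So $g=ug_*u'$ with $u'$ trivial near $z$. By \eqref{eq_conj}, the elements $\tilde u=k_2uk_2^{-1}$ and $\tilde u'=k_1^{-1}u'k_1$ of $P$ lie in $G_{U_1}$. Using (R4), we get
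\[ k_2gk_1=\tilde u\,k_2\,(g_*k_1g_*^{-1})\,g_*\tilde u'=\tilde u\,(g_*k_1g_*^{-1})\,k_2\,g_*\tilde u'. \]
The first equality preserves the labels, by the choice of $u$ and $u'$. So does the second, because $k_2$ and $g_*k_1g_*^{-1}$ are supported in disjoint balls. This proves the claim. We may thus assume that the letters with any given label are consecutive.

\smallskip
\textit{Removing the letters with one label.}
Let $R=k_ng_{n-1}\cdots g_1k_1$ be the subword spanned by the letters with label $y$. Each $g_l$ carries the target of $k_l$ to the source of $k_{l+1}$. Since $p_1$ and $p_2$ lie in different $G$-orbits, these two points are equal, so $g_l$ lies in $H_1^1$ or $H_2^1$.

As an automorphism, $R$ is regular except possibly at $p=s(k_1)$. All letters of $w$ outside $R$ are regular along the trajectory of $y$, and $w$ is the identity, so $R$ is regular at $p$ too. Hence $R$ equals some $x\in G_{U_1}$ in $T_\mu$. In particular the target of $k_n$ lies in $Gp$, so it equals $p$.

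Suppose that $p=p_2$. Then $R$ is a product of letters $\hat s_j^{\pm1}$, elements of $H_2^1$ and subwords $fgf^{-1}$ with $g\in H_1^1$. So $R$ and $x$ both lie in $\Pi$, and $R=x$ in $P$. Suppose instead that $p=p_1$. Then $R=f^{-1}R'f$ with $R'\in\Pi$, for the same reason. Since $x\in H_1^1$, also $fxf^{-1}\in\Pi$. So $R'=fxf^{-1}$, and again $R=x$ in $P$.

\smallskip
Doing this for every label, we find that $w$ equals an element of $G_{U_1}$ in $P$. This element is trivial in $T_\mu$, and hence in $P$.
\end{proof}

\subsection{Proof of the Main Theorem}

The group $T_\mu$ is saturated by Lemma \ref{lem_singular}. The orbit $Gx_*$ contains neither $p_1$ nor $p_2$, so the germ group of $T_\mu$ at $x_*$ is still generated by the contraction $c_*$. By Proposition \ref{prop_factor} and Theorem \ref{thm_criterion}, $[T_\mu,T_\mu]$ is finitely presented. By Propositions \ref{prop_simple} and \ref{prop_menger}, it is a simple dense subgroup of $\Homeo(\mu)$ with non-trivial elements supported in every non-empty open set. It contains $L$ by Proposition \ref{prop_G}. \qed

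\begin{question}
Can $[T_\mu,T_\mu]$ be chosen of type $F_\infty$? Is there a group with properties (1)--(3) of the Main Theorem that has a short explicit presentation?
\end{question}

\begin{question}
Does the Main Theorem hold for the higher-dimensional Menger compacta and for the Hilbert cube?
\end{question}

\end{document}
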